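\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbf G}
\newcommand{\BM}{\mathbf M}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fl}{\mathfrak l}
\newcommand{\Fe}{\mathfrak e}
\newcommand{\Fn}{\mathfrak n}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\mathsf D}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\minht}{minht}

\begin{document}

\title[Equidistribution in windows of arbitrary shape]{Effective equidistribution of semisimple orbits in shrinking windows of arbitrary shape}
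\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an $\varepsilon$ in the exponent, the resolution at which a periodic orbit of a semisimple group equidistributes in a congruence quotient. The resolution is given by a window: a symmetric convex body in the Lie algebra, of any eccentricity, that is closed under the bracket. The only obstruction is an intermediate orbit too small to meet most translates of the window. The centralizer is arbitrary and the estimates are uniform in the level. The unit ball recovers a theorem of Wieser, and thin neighborhoods of a maximal compact subgroup give the optimal scale on locally symmetric spaces.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Ratner \cite{Ratner} and of Mozes and Shah \cite{MS}, a large periodic orbit of a semisimple group that stays out of the cusps is close to being equidistributed in an orbit of a larger group. We ask how finely this equidistribution can be observed. The setting is the following.
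\begin{itemize}
\item $\G<\SL_N$ is a connected semisimple $\Q$-group, and $G=\G(\R)$ has identity component $G^+$. Its Lie algebra $\Fg$ carries a Euclidean norm with $\|[v,w]\|\le\|v\|\|w\|$.
\item $\Gamma<\G(\Z)$ is a congruence subgroup and $X=\Gamma\backslash G$.
\item $H<G$ is nontrivial, connected and semisimple, with no compact factor.
\item $Y=xH$ is a periodic orbit, $x=\Gamma g$, and $|g|=\max(\|g\|,\|g^{-1}\|)$.
\end{itemize}
A connected $\Q$-group is of \emph{class $\mathcal H$} if its radical is unipotent. An \emph{intermediate orbit} is a set $Z=xL$, where $H\subset L=g^{-1}\BM(\R)^+g$ and $\BM<\G$ is of class $\mathcal H$. It has finite Riemannian volume $\vol(Z)$ and an $L$-invariant probability measure $\mu_Z$. We call $\Fl=\mathrm{Lie}(L)$ the Lie algebra of $Z$. Both $xG^+$ and, by Borel density, $Y$ are intermediate orbits.

Our starting point is the following result. We refer to \cite{Wieser} for the discriminant, the minimal height in the cusp $\minht$, and the Sobolev norms $\mathcal S_d$.

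\begin{theorem}[Wieser \cite{Wieser}]\label{thm:W}
There are $\delta>0$ and $d\ge1$ such that, if every orbit $\Gamma\BM(\R)g\supset Y$ with $\BM\neq\G$ of class $\mathcal H$ has discriminant at least $D$, then
\[
|\mu_Y(f)-\mu_{xG^+}(f)|\ll_{G,H,\Gamma}D^{-\delta}\minht(Y)\,\mathcal S_d(f).
\]
\end{theorem}

This detects balls whose radius is a small negative power of $D$. We replace balls by sets of a much more general shape, and the small power by the correct one.

\begin{definition}
A \emph{window} in a subalgebra $\Fe\subset\Fg$ is a compact symmetric convex set $B$ that spans $\Fe$, lies in the unit ball, and satisfies $[B,B]\subset B$. We write $|\cdot|_B$ for the norm with unit ball $B$.
\end{definition}

The bracket condition makes $\exp(B)$ an approximate subgroup. Balls are windows. So is
\begin{equation}\label{eq:tube}
B_{\mathfrak s,r}=\{v\in\Fg:\|v\|\le\tfrac12,\ \mathrm{dist}(v,\mathfrak s)\le\tfrac r2\}
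\end{equation}
for every $r\in(0,1]$ and every subalgebra $\mathfrak s$, whatever its position relative to $H$.

Let $Z$ be an intermediate orbit and $B$ a window in its Lie algebra. For a function $f$ on $Z$, and an intermediate orbit $Z'\subset Z$ with Lie algebra $\Fl'$, put
\[
\|f\|_B=\max\Big(\sup|f|,\ \sup_{z,\,v\ne0}\frac{|f(z\exp v)-f(z)|}{|v|_B}\Big),
\qquad
\vol_B(Z')=\frac{\vol(Z')}{\Leb_{\Fl'}(B\cap\Fl')}.
\]
The ratio
\[
E_B(Z',Z)=\vol_B(Z')/\vol_B(Z)
\]
is, up to constants, the mean number of times that $Z'$ crosses a translate of the window in $Z$. Our main theorem says that these first moments decide equidistribution.

\begin{theorem}[Equidistribution in arbitrary windows]\label{thm:main}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $Q\ge2$ with $|g|\le Q$, and let $Z$ be an intermediate orbit with $\vol(Z)\le Q$. Let $B$ be a window in the Lie algebra of $Z$ that contains the ball of radius $1/Q$.
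\begin{enumerate}
\item[(a)] If $E_B(Z',Z)\ge Q^{\varepsilon}$ for all intermediate orbits $Z'\subsetneq Z$, then
\[
|\mu_Y(f)-\mu_Z(f)|\ll Q^{-\delta}\|f\|_B\qquad\text{for all }f.
\]
\item[(b)] For every intermediate orbit $Z'\subset Z$ there is $f\ge0$ with $\|f\|_B\ll1$, $\mu_Y(f)=1$ and $\mu_Z(f)\ll E_B(Z',Z)$.
\end{enumerate}
The exponent $\delta$ and the implicit constants depend on $\G<\SL_N$, the norm, $H$ and $\varepsilon$. They do not depend on $\Gamma$.
\end{theorem}

By (b), the conclusion of (a) fails for large $Q$ as soon as one of the ratios is below $Q^{-\varepsilon}$. The criterion is therefore sharp up to $Q^{\varepsilon}$, for each individual orbit and window. In \S\ref{sec:cor} we derive Theorem~\ref{thm:W}, with a Lipschitz norm, from the case where $B$ is the unit ball.

\subsection{Earlier results}
Polynomial rates for periodic semisimple orbits were first obtained by Einsiedler, Margulis and Venkatesh \cite{EMV} when the centralizer of $H$ is finite. Aka, Einsiedler, Li and Mohammadi \cite{AELM} treated a family with infinite centralizer, and Theorem~\ref{thm:W} covers all centralizers. Adelic versions are in \cite{EMMV} for maximal subgroups, and in the work of Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} for anisotropic $\G$. For orbits that are not periodic see, for instance, \cite{LM,Lin,LMY}. These theorems provide some positive exponent, and do not identify the scale at which equidistribution stops.

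Optimal scales have been reached in particular cases by automorphic methods. Jana and Kamber \cite{JK} prove optimal almost-covering of $\SL_n(\Z)\backslash\SL_n(\R)/\mathrm{SO}(n)$ by Hecke points for $n=2,3$, and for all $n$ under a density hypothesis. Humphries and Radziwi\l\l\ \cite{HR} study the analogous question for torus orbits.

\begin{remark}[Intermediate limits]
Some $Z$ always satisfies the hypothesis of (a). Given a window $B$ in $\Fg$, let $Q$ bound $|g|$, $\vol(xG^+)$ and the inverse inradius of $B$. Choose $Z$ so that $Q^{2\varepsilon\dim Z}\vol_B(Z)$ is within a factor $Q^\varepsilon$ of its infimum. Then (a) applies, with a fixed power of $Q$ and a smaller $\varepsilon$. This gives approximation by an intermediate orbit, as in \cite{EMV,ELMW}, for every window.
\end{remark}

\begin{remark}[What is not proved]
We do not know whether $Q^\varepsilon$ can be replaced by any quantity tending to infinity, at the price of an error $o(1)$. We have not computed $\delta$.
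\end{remark}

\subsection{A special case: Locally symmetric spaces}
Fix $\Gamma$ and a maximal compact subgroup $K<G^+$ with Lie algebra $\mathfrak k$. For an intermediate orbit $Z$ with Lie algebra $\Fl$ put
\[
t_r(Z)=\vol(Z)\cdot\Leb(\text{image of $B_{\mathfrak k,r}$ in }\Fg/\Fl).
\]
If $\Fl$ is stable under the Cartan involution, then $Z$ projects to a totally geodesic subspace of $xG^+/K$, of codimension $k$ say, and $t_r(Z)\asymp\vol(Z)r^k$. Below, balls are counted with multiplicity, that is, after lifting to $G^+/K$.

\begin{corollary}\label{cor:sym}
For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for $0<r<1/2$ and $|g|\le1/r$. Suppose that $t_r(Z)\ge r^{-\varepsilon}$ for all intermediate orbits $Z\ne xG^+$. Then, outside a set of centers of measure $O(r^\delta)$, the image of $\mu_Y$ gives a ball of radius $r$ in $xG^+/K$ its expected mass times $1+O(r^\delta)$.

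If instead $t_r(Z)\le r^\varepsilon$ for one intermediate orbit, then only a proportion $O(r^\varepsilon)$ of these balls meets the image of $Y$.
\end{corollary}

For example, a totally geodesic surface of area $a$ in a Bianchi orbifold equidistributes in almost all balls of radius $a^{-1+\varepsilon}$, and misses almost all balls of radius $a^{-1-\varepsilon}$. Round windows cannot detect this, since in the frame bundle equidistribution already fails below the radius $a^{-1/3}$.

\subsection{Ideas of the proof}
The proof has two independent parts.

\subsubsection{Windows containing a fixed ball of the acting group}
If $E_B$ is large, most points of the orbit have a close neighbor on another sheet. As in Ratner's work and in \cite{EMV,Wieser}, unipotent shearing turns such pairs into almost invariance. We measure this invariance in the smallest window that contains the sheared displacements. That window spans an exact subalgebra, which turns out to be rational. The spectral gap on the corresponding orbit then gives equidistribution with no loss of scale. The closing lemma and the avoidance results used in \cite{Wieser} are not needed.

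\subsubsection{Rounding a general window}
Let $\Delta(B)$ be the relative entropy of the orbit measure smoothed by $B$. For $h$ in the acting group, invariance and submodularity of entropy \cite{KV,Madiman} give, roughly,
\[
2\Delta(B)\le\Delta(B+hB)+\Delta(B\cap hB).
\]
So we replace $B$ at random by one of the two sets on the right, and repeat. The logarithm of the volume is a martingale and moves by about $\sqrt{\log Q}$ in $O(\log Q)$ steps. In the same time the shape drifts to one to which the first part applies. If an intermediate orbit becomes critical on the way, we split the problem there and use induction.

Submodularity over boxes is also central to the multislicing method of B\'enard and He \cite{BH}. The splitting imitates the use of critical subspaces for Brascamp--Lieb inequalities \cite{BCCT}.

\subsection{Overview}
\begin{itemize}
\item \S\ref{sec:prelim} collects facts about windows.
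\item \S\ref{sec:gap} establishes a uniform spectral gap on intermediate orbits.
\item \S\ref{sec:height} shows that close returns generate rational subalgebras.
\item \S\ref{sec:step} and \S\ref{sec:round} carry out the two parts described above.
\item \S\ref{sec:proof} proves Theorem~\ref{thm:main}, and \S\ref{sec:cor} derives its consequences.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Put $n=\dim G$, and write $\Fl[r]$ for the ball of radius $r$ in a subspace $\Fl\subset\Fg$. The letters $A$ (large) and $c,\delta$ (small) denote positive constants that may change from line to line. Like all implicit constants, they may depend on $\G<\SL_N$, the norm, $H$, and the parameters $\varepsilon,\eta$ when these are present. The one exception is that the constant in an exponent $O(\eta)$ or $O(\eta^2)$ depends only on $n$.

We assume that $\varepsilon<1$ and that $Q$ is large, since (a) is trivial for bounded $Q$. A small constant $c_0\le1/(2n)$, independent of $\varepsilon$ and $\eta$, is fixed in \S\ref{sec:height}. For measures, $\|\cdot\|$ is the total variation norm, $\mu*\varphi$ is convolution for the right action, and $\mu b$ is the translate of $\mu$ by $b$.

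\subsection{Windows}
Let $B$ be a window in the Lie algebra $\Fe$ of an intermediate orbit $Z_2$. Let $d_B$ be the left-invariant length metric defined by $|\cdot|_B$, on the group and on $Z_2$. We write $d$ when $B$ is the unit ball. For measures on $Z_2$ put
\[
\dd_B(\mu,\mu')=\sup\{|\mu(f)-\mu'(f)|:\|f\|_B\le1\}.
\]
Then $\dd_B\le\dd_{B'}$ for $B'\subset B$. This remains true if $B'$ spans the Lie algebra of a smaller orbit that carries both measures.

In a basis orthonormal for the John ellipsoid of $B$, the structure constants of $\Fe$ are $O(1)$. Hence the Baker--Campbell--Hausdorff series and its derivatives converge on $cB$ uniformly in $B$, and $\Ad(\exp v)$ has $B$-operator norm less than $3$ for $v\in B$. Together with the inverse function theorem this gives the following, uniformly in $B$ and in $s\le c$.
\begin{enumerate}
\item[(W1)] $\exp(sB)$ contains the $d_B$-ball of radius $s/2$.
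\item[(W2)] There are smooth probability measures $\varphi_s$ on $\exp(sB)$ such that $\|\varphi_s\exp(v)-\varphi_s\|\ll|v|_B/s$. For $|F|\le1$, the $k$-th derivatives along $B$ of $z\mapsto\int F(zb)\,d\varphi_s(b)$ are $O_k(s^{-k})$.
\item[(W3)] Let $Z\subset Z_2$ be an intermediate orbit with Lie algebra $\Fl$. Let $C$ be the intersection of $cB$ with the orthogonal complement of $\Fl$ for the John ellipsoid. The map $(v,w)\mapsto\exp v\exp w$ is injective on $c(B\cap\Fl)\times C$, and its image contains a $d_B$-ball of radius $\gg1$. The map $Z\times C\to Z_2$, $(z,w)\mapsto z\exp w$, is a local diffeomorphism. It pulls $\mu_{Z_2}$ back to a measure of density $\asymp E_B(Z,Z_2)$ with respect to the product of $\mu_Z$ and the uniform probability on $C$.
\end{enumerate}
Comparison with the John ellipsoid also gives
\begin{equation}\label{eq:proj}
E_B(Z,Z_2)\asymp\frac{\vol(Z)}{\vol(Z_2)}\Leb(\text{image of $B$ in }\Fe/\Fl).
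\end{equation}

\subsection{Generating a window}
The first lemma is of a kind familiar from the theory of the joint spectral radius \cite{Bochi}.

\begin{lemma}\label{lem:norm}
Let $|\cdot|$ be a Euclidean norm on a subspace of $\Fg$ and let $M\ge1$. There is a Euclidean norm $|\cdot|'$ with $|\cdot|\le|\cdot|'\le M^n|\cdot|$ and the following property. Every operator of norm at most $1$ for $\|\cdot\|$, and at most $M$ for $|\cdot|$, has norm at most $n$ for $|\cdot|'$.
\end{lemma}

\begin{proof}
Take a $\|\cdot\|$-orthonormal basis that is orthogonal for $|\cdot|$, with lengths $w_1\le\dots\le w_m$. Define new lengths by $w'_m=w_m$ and $w'_{i+1}/w'_i=\max(1,w_{i+1}/(Mw_i))$. Then $w_i\le w_i'\le M^nw_i$ and $w'_i/w'_j\le\max(1,w_i/(Mw_j))$. The entries of the operator satisfy $|a_{ij}|\le\min(1,Mw_j/w_i)$, so $|a_{ij}|w_i'/w_j'\le1$.
\end{proof}

For $\mathcal E\subset\Fg[c_0]$, let $\langle\mathcal E\rangle$ be the closed symmetric convex hull of all iterated brackets of elements of $\mathcal E$, including $\mathcal E$ itself. It is the smallest window containing $\mathcal E$.

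\begin{lemma}\label{lem:depth}
Let $B\subset\Fg[c_0]$ be a window, and let $\mathcal E\subset B$ satisfy $\langle\mathcal E\rangle\supset\tau B$. Then the symmetric convex hull of the brackets of depth $O_\tau(1)$ in $\mathcal E$ contains $\frac\tau3B$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:norm} to the John norm of $B$ and the operators $c_0^{-1}\ad v$, $v\in B$. We obtain a norm $\asymp|\cdot|_B$ in which each such $\ad v$ has norm at most $nc_0\le1/2$. A bracket of depth at least $k$ has the form $\pm\ad v_1\cdots\ad v_k(v)$ with $v_i,v\in B$, so it lies in $O(2^{-k})B$. Let $C_k$ be the closed symmetric convex hull of the brackets of smaller depth. For some $k=O_\tau(1)$ we get $\tau B\subset C_k+\frac\tau2B$. Comparing support functions gives $\frac\tau2B\subset C_k$.
\end{proof}

\section{Spectral gap on intermediate orbits}\label{sec:gap}

Fix a homomorphism $\SL_2(\R)\to H$ that is nontrivial in every simple factor. Let $u_t$ be the image of the upper unipotent subgroup, and $\partial_0$ the derivative along the image of $\mathrm{SO}(2)$. Given a measure $\nu$, put $\mathcal S(f)=\|f\|_{L^2(\nu)}+\|\partial_0f\|_{L^2(\nu)}$.

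We use property $(\tau)$ in the following form; see \cite{Clozel} and \cite[\S6]{EMV}. There is $\kappa\in(0,1)$ such that, for every congruence subgroup $\Gamma$, the invariant probability measure $\nu$ on any periodic $H$-orbit satisfies
\begin{equation}\label{eq:mix}
\Big|\int f_1(z)f_2(zu_t)\,d\nu-\nu(f_1)\nu(f_2)\Big|\ll(1+|t|)^{-\kappa}\mathcal S(f_1)\mathcal S(f_2).
\end{equation}
We extend this to intermediate orbits by a limiting argument in the spirit of Burger and Sarnak \cite{BS}.

\begin{lemma}\label{lem:comp}
Let $Z=xL$ be an intermediate orbit and $L^0$ the normal closure of $H$ in $L$. Then $Z^0=xL^0$ is an intermediate orbit. The $H$-ergodic components of $\mu_Z$ are the measures $\mu_{Z^0}b$, $b\in L$, and each of them satisfies \eqref{eq:mix}.
\end{lemma}

\begin{proof}
The group $L^0$ comes from a perfect $\Q$-group $\BM^0$, namely the normal closure in $\BM$ of the $\Q$-group of $Y$. So $Z^0$ is an intermediate orbit. By the Mautner phenomenon $H$ acts ergodically on it. Choose $m\in\BM^0(\R)^+$ with $\Gamma mgH$ dense in $Z^0$ and, by real approximation, $m_i\in\BM^0(\Q)$ with $m_i\to m$. The orbits $Y_i=\Gamma m_igH\subset Z^0$ are periodic and meet a fixed compact set.

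By \cite{MS}, along a subsequence their measures converge to a homogeneous probability measure $\nu$, and $Y_i\subset(\operatorname{supp}\nu)g_i$ with $g_i\to e$. Thus $\operatorname{supp}\nu$ contains $\Gamma mg$ and equals $Z^0$. Hence $\nu=\mu_{Z^0}$. The estimate \eqref{eq:mix} passes to the limit for $f_i\in C_c^\infty(X)$, and extends by density.

Since $L^0$ is normal, $\mu_Z$ is an average of the measures $\mu_{Z^0}b$. The semisimple group $H$ acts trivially on $\Fl/\Fl^0$. So modulo $L^0$ we may take $b$ to centralize $H$, and then \eqref{eq:mix} carries over to $\mu_{Z^0}b$.
\end{proof}

We call these measures the \emph{components} of $Z$. If $\xi\in L^2(Z)$ is orthogonal to the $H$-invariant functions, and $\mathcal O$ is a fixed identity neighborhood in $H$, then
\begin{equation}\label{eq:gap}
\|\xi\|_2\ll_{\mathcal O}\sup_{h\in\mathcal O}\|h\xi-\xi\|_2.
\end{equation}
To see this, average $\xi$ over $\mathrm{SO}(2)$ and apply \eqref{eq:mix} on each component with one large $t$.

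For a window $B$ in $\Fl$, define the \emph{width} $\theta_B(Z)=\sup_{z\in Z}d_B(z,Z^0)$. We write $\theta(Z)$ when $B=\Fl[1]$. Note that $\theta(Y)=0$. Any two components differ by a translation of $d_B$-length at most $2\theta_B(Z)$, so
\begin{equation}\label{eq:width}
\dd_B(\nu,\mu_Z)\le2\theta_B(Z)\quad\text{for every component }\nu.
\end{equation}

\begin{lemma}\label{lem:width}
Let $Z_1\subset Z$ be intermediate orbits with Lie algebras $\Fl_1\subset\Fl$, and let $B$ be a window in $\Fl$. Suppose that $\sigma$ is sufficiently small, that $\theta_{B\cap\Fl_1}(Z_1)\le\sigma$, and that $\dd_B(\mu_{Z_1}b,\mu_{Z_1})\le\sigma$ for all $b\in\exp B$. Then $\theta_B(Z)\ll\sigma$. The same holds if the last assumption is replaced by $\dd_B(\mu_{Z_1},\mu_Z)\le\sigma$.
\end{lemma}

\begin{proof}
The function $F=\min(1,d_B(\cdot,Z^0))$ is $L^0$-invariant, because $L^0$ is normal. Write $z\in Z_1$ as $z_0b_1$ with $z_0\in Z^0$ and $d_B(e,b_1)\le\sigma$. Then $F(z)\le\sigma$, and for $b\in\exp B$,
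\[
F(zb)=F(z_0b\cdot b^{-1}b_1b)=F(xb)+O(\sigma).
\]
Integrating over $Z_1$ gives $F(xb)\ll\sigma$. By (W1), every value of $F$ in $[0,c]$ is of the form $F(xb)$. As $Z$ is connected, $F\ll\sigma$ everywhere. The last statement follows because $\mu_Z$ is $L$-invariant and translation by $b$ distorts $\|\cdot\|_B$ boundedly.
\end{proof}

\begin{lemma}\label{lem:mass}
Let $Z$ be an intermediate orbit.
\begin{enumerate}
\item[(i)] Let $P\ge\max(2,|g|,\vol Z)$, $s\in(0,1]$ and $\theta(Z)\le s/4$. Every component gives mass $\gg_sP^{-A}$ to every ball of radius $s$ in $Z$ centered within distance $1$ of $x$.
\item[(ii)] Let $|g|\le Q$ and $\theta(Z)\le1$. The injectivity radius of $X$ is at least $Q^{-A}$ outside a set of $\mu_Z$-measure $O(1/Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) As $\Gamma\subset\SL_N(\Z)$, the injectivity radius near $x$ is $\gg P^{-A}$. So $\mu_Z$, and hence some component, gives mass $\gg_sP^{-A}$ to the concentric ball of radius $s/2$. The other components are translates of this one by at most $s/2$.

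(ii) Each component is $u_t$-ergodic, so it has a generic point $\Gamma g'$ with $|g'|\ll Q$. All subgroups of the lattice $\Z^Ng'$ have covolume at least $\rho$, where $\rho=Q^{-A}$. By quantitative nondivergence \cite[\S5]{KM}, the proportion of time during which $\Z^Ng'u_t$ has a nonzero vector shorter than $\rho'$ is $\ll(\rho'/\rho)^{c}$. Take $\rho'=\rho Q^{-1/c}$. The injectivity radius is bounded below by a power of the length of the shortest vector.
\end{proof}

\section{Heights and close returns}\label{sec:height}

A connected $\Q$-group is of class $\mathcal H$ exactly when it is generated over $\mathbb C$ by one-parameter unipotent subgroups. Such a group $\BM<\SL_N$ is a product of at most $2N^2$ of them \cite[\S2.2]{Borel}. Hence it has bounded degree, and it is cut out by polynomials of degree at most some $d_0=d_0(N)$.

Let $\mathcal R$ be the space of polynomials of degree at most $d_0$ on $\mathrm{Mat}_N$, and let $I(\BM)\subset\mathcal R$ consist of those vanishing on $\BM$. Then $\BM$ is the stabilizer of $I(\BM)$ under right translation. Having no characters, $\BM$ is the stabilizer of a vector in $V=\bigwedge\mathcal R$. In particular,
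\begin{equation}\label{eq:obs}
\BM\text{ is the pointwise stabilizer of }V^{\BM}.
\end{equation}
We fix $c_0\le1/(2n)$ so small that the following holds for $v\in\Fg[c_0]$. If $\exp v$ has an integral characteristic polynomial on a $v$-invariant subspace of $V$, then $v$ is nilpotent on that subspace.

In this section $Z=xL$ is an intermediate orbit with $\Q$-group $\BM$, and $P\ge\max(2,|g|,\vol Z)$. We assume that $\theta(Z)$ is smaller than a suitable constant. The next lemma compares height and volume; for semisimple groups see \cite[\S17]{EMV}.

\begin{lemma}\label{lem:height}
$\mathrm{Lie}(\BM)$ has a basis of integral matrices of norm $\ll P^A$.
\end{lemma}

\begin{proof}
Let $s$ be a small constant and $b_1,b_2\in\exp\Fl[c]$. Apply \eqref{eq:mix} on $Z^0$ to the functions $\max(0,2s-d(\cdot,xb_i))$. By Lemma~\ref{lem:mass}(i), for one $t\ll P^A$ independent of $b_1,b_2$, there are $b_i'\in L$ with $d(b_i,b_i')\le2s$ and $xb_1'u_t=xb_2'$. Then $gb_1'u_tb_2'^{-1}g^{-1}$ is an element of $\Gamma\cap\BM(\R)$ of norm $\ll P^A$.

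Suppose that $F\in\mathcal R$ vanishes at all these elements. Put $\Phi(b_1,b_2)=F(gb_1u_tb_2^{-1}g^{-1})$, and let $m$ be the maximum of $|\Phi|$ on $(\exp\Fl[c])^2$. Along a coset of a one-parameter subgroup generated by an element of $\Fl[1]^2$, the function $\Phi$ solves a monic linear differential equation of bounded order with bounded constant coefficients. By compactness, solutions $\phi$ of such equations satisfy
\[
\sup_{[-1,1]}(|\phi|+|\phi'|)\ll\sup_{[0,c]}|\phi|.
\]
Using this along rays from the identity gives $|\Phi|\ll m$ on $(\exp\Fl[1])^2$. Using it again bounds the derivative of $\Phi$ by $O(m)$ in a fixed neighborhood of $(\exp\Fl[c])^2$. Every point of that set is within $O(s)$ of a zero of $\Phi$. So $m\ll sm$, and $m=0$ if $s$ is small. By Zariski density, $F\in I(\BM)$.

Thus $I(\BM)$ is defined by integral linear equations of size $\ll P^A$. By Cramer's rule the same is true of its stabilizer $\mathrm{Lie}(\BM)$, and the lemma follows.
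\end{proof}

Fix an exponent $A_0$. Call $v\in\Fg[c_0]$ a \emph{return} if
\[
xbu_{-t}\exp v=xb'u_{-t'}
\]
for some $b,b'\in L$ within distance $1$ of the identity in $L$ and some $t,t'\in[0,P^{A_0}]$.

\begin{lemma}\label{lem:exact}
Let $\Omega$ be a set of returns and $\Fl'$ the subalgebra generated by $\Fl$ and $\Omega$. Then $\Fl'$ is the Lie algebra of an intermediate orbit. Every window $B'$ in $\Fl'$ that contains $\Fl[c_0]\cup\Omega$ contains $\Fl'[cP^{-A}]$, where $A$ depends on $A_0$.
\end{lemma}

\begin{proof}
Transport all integral structures by $g$, so that the stabilizer $g^{-1}\Gamma g$ of $x$ is integral. This distorts norms by $O(P^A)$. For $v\in\Omega$ let
\[
\gamma_v=bu_{-t}\exp(v)u_{t'}b'^{-1}\in g^{-1}\Gamma g.
\]
Let $\Fn$ be the ideal of $\Fl'$ generated by $\Fl$. As $v$ is small, $\ad v$ and $\Ad(\exp v)$ have the same invariant subspaces. So $\Fn$ is the smallest subspace containing $\Fl$ that is invariant under $\ad\Fl$ and all $\Ad\gamma_v$.

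Take the basis of $\Fl$ from Lemma~\ref{lem:height}. Then $\Fn$ is spanned by the integral vectors obtained from it by applying at most $n$ operators $\ad y$ or $\Ad\gamma_v$, with $y$ in that basis. These operators have $B'$-norm $\ll P^A$, because $B'\supset\Fl[c_0]\cup\Omega$ and $\Ad u_t$ is polynomial in $t$. So the spanning vectors have $B'$-norm, and hence Euclidean norm, $\ll P^A$. Cramer's rule gives
\begin{equation}\label{eq:ideal}
B'\supset\Fn[cP^{-A}].
\end{equation}
Moreover $\Fn$ is rational and is spanned by conjugates of $\Fl$. So it is the Lie algebra of a group $\mathbf N$ of class $\mathcal H$.

The lattice of integral points of $W=V^{\mathbf N}$ has a basis of size $\ll P^A$. The algebra $\Fl'$ acts on $W$ by a representation $\pi$, whose kernel is $\Fn$ by \eqref{eq:obs}. Since $L$ acts trivially on $W$, the operator $\exp\pi(v)=\gamma_v|_W$ is integral. By the choice of $c_0$, the operator $\pi(v)=\log(\gamma_v|_W)$ is nilpotent, and it is rational with bounded denominator.

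Hence $\pi(\Fl')$ is the Lie algebra of the $\Q$-group generated by the unipotent groups $\exp(\R\pi(v))$. Take the preimage of this group in the stabilizer of $W$ in $\G$. Its identity component is of class $\mathcal H$ and has Lie algebra $\Fl'$. This proves the first assertion.

The brackets $w_i$ of at most $n$ elements of $\Omega$ lie in $B'$. The matrices $\pi(w_i)$ span $\pi(\Fl')$, have bounded denominators, and have entries $\ll P^A$. So for $w\in\Fl'[1]$ we can write $\pi(w)=\sum a_i\pi(w_i)$ with at most $n$ terms and $a_i\ll P^A$. Now apply \eqref{eq:ideal} to $w-\sum a_iw_i\in\Fn$.
\end{proof}

\section{Passing to a larger orbit}\label{sec:step}

\begin{proposition}\label{prop:step}
Let $Z\subset Z_2$ be intermediate orbits with Lie algebras $\Fl\subset\Fe$. Assume that $|g|\le Q$, $\vol(Z_2)\le Q$ and $\theta(Z)\le Q^{-\varepsilon}$. Let $B$ be a window with
\[
\Fl[c_0]\cup\Fe[1/Q]\subset B\subset\Fe[c_0]\qquad\text{and}\qquad E_B(Z,Z_2)\ge Q^\varepsilon.
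\]
Then there is an intermediate orbit $Z'$, with Lie algebra $\Fl'$, such that $Z\subsetneq Z'\subset Z_2$ and $\dd_{B\cap\Fl'}(\mu_Z,\mu_{Z'})\ll Q^{-\delta}$.
\end{proposition}

\begin{proof}
Write $\mu=\mu_Z$, $E=E_B(Z,Z_2)$ and $P=\max(Q,\vol Z)$. We have both $E\ge Q^\varepsilon$ and $E\gg\vol(Z)Q^{-n-1}$, so $E\gg P^{\varepsilon/(n+2)}$. Put
\[
R=E^{1/(2n)},\qquad T=R^{1/(2n)},\qquad S=\min(Q^{\varepsilon/2},T^{\kappa/16}).
\]
Then $\log T\gg\log P$ and $S\ge Q^\delta$.

\emph{Step 1: Close pairs.}
Let $C$ be as in (W3). Choose $(z,w)$ at random from the product of $\mu$ and the uniform probability on $R^{-1}C$. Let $(z',w')$ be a second copy, conditionally independent given the point $z\exp w$. Then $z$ and $z'$ both have law $\mu$, and $z'=z\exp v$, where $\exp v=\exp(w)\exp(-w')$ and $|v|_B\ll1/R$.

By (W3), each preimage of a point of $Z_2$ contributes an amount $p_i\ll R^n/E=E^{-1/2}$ to the density of $z\exp w$ with respect to $\mu_{Z_2}$. So the two copies coincide with probability
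\[
\int\frac{\sum p_i^2}{\sum p_i}\,d\mu_{Z_2}\ll E^{-1/2}.
\]
If they differ, the injectivity in (W3) gives $v\notin\Fl$.

Write $\mathcal A_If(z)$ for the average of $f(zu_t)$ over an interval $I$. If $f$ is bounded by $1$ and $1$-Lipschitz on $Z$, then \eqref{eq:mix} gives, for each component $\nu$,
\begin{equation}\label{eq:erg}
\|\mathcal A_If-\nu(f)\|_{L^2(\nu)}\ll|I|^{-\kappa/2}.
\end{equation}
Take $f=\max(0,1-d(x,\cdot))$ and use Lemma~\ref{lem:mass}(i). For $A_0$ large, points of the form $xbu_{-t}$ with $d(e,b)\le1$ and $0\le t\le P^{A_0}$ have $\mu$-measure at least $9/10$. Hence, with probability at least $1/2$, the vector $v$ lies in the set $\Omega_0$ of returns with $v\notin\Fl$ and $|v|_B\ll1/R$.

\emph{Step 2: Shearing.}
Put $v(t)=\Ad(u_{-t})v$, a polynomial of degree less than $n$. For $\Omega\subset\Omega_0$ let
\[
B(\Omega)=\big\langle\Fl[c_0]\cup\{Sv(t):v\in\Omega,\ 0\le t\le T\}\big\rangle.
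\]
Since $|Sv(t)|_B\ll T^n/R=T^{-n}$, we have $B(\Omega)\subset B$. By Lemma~\ref{lem:exact}, $B(\Omega)$ spans the Lie algebra of an intermediate orbit $Z(\Omega)\subset Z_2$.

For $w$ in that algebra define the seminorm $N_k(w)=\sup|\mu(\partial_wf)|$. The supremum runs over smooth $f$ on $Z(\Omega)$ all of whose derivatives of order $0,\dots,k$ along $B(\Omega)$ are bounded by $1$. These seminorms decrease in $k$ and vanish on $\Fl$. They also satisfy
\begin{equation}\label{eq:bracket}
N_{k+1}([w,w'])\le N_k(w)+N_k(w')\qquad(w,w'\in B(\Omega)).
\end{equation}

\begin{claim}
Suppose that $v\in\Omega$ with probability at least $\frac12T^{-\kappa/4}$. Then there is $\Omega'\subset\Omega$, with at least half of that probability, such that $N_2(Sv(t))\ll1/S$ for all $v\in\Omega'$ and $t\in[0,T]$.
\end{claim}

Fix a function $f$ as in the definition of $N_2$, a time $t_0\in[0,T]$, and an interval $I\subset[0,T]$ of length $T^{1/2}$ containing $t_0$. For $v\in\Omega$ the $B(\Omega)$-norm of $v(t)$ is at most $1/S$ on $[0,T]$. As $v(t)$ is a polynomial, it varies by $O(S^{-1}T^{-1/2})$ on $I$. Since $z'u_t=zu_t\exp v(t)$, Taylor's formula gives
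\[
\mathcal A_If(z')-\mathcal A_If(z)=\mathcal A_I(\partial_{v(t_0)}f)(z)+O(S^{-2}).
\]
Expand $v(t_0)$ in a fixed basis $e_i$, orthonormal for the John ellipsoid of $B(\Omega)$. Apply \eqref{eq:erg} and \eqref{eq:width} to $f$ and to the $\partial_{e_i}f$. Each average equals the corresponding $\mu$-integral, up to a uniform error $O(Q^{-\varepsilon})$ and an error of $L^2(\mu)$-norm $O(T^{-\kappa/4})$. By Cauchy--Schwarz,
\[
\mathbb E\big[\,|\mu(\partial_{v(t_0)}f)|\ \big|\ v\in\Omega\big]\ll S^{-2}+Q^{-\varepsilon}+T^{-\kappa/8}\ll S^{-2}.
\]
Among the functionals $w\mapsto\mu(\partial_wf)$, choose a basis of their span with at least half the largest possible determinant. Then $N_2$ is at most twice the sum of the absolute values of these at most $n$ functionals. By interpolation, $\sup_tN_2(v(t))$ is controlled by its values at $n$ equally spaced times. So the conditional expectation of $\sup_tN_2(v(t))$ is $O(S^{-2})$. Markov's inequality proves the claim.

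\emph{Step 3: Choice of the window.}
Define $\Omega_{j+1}=\Omega_j'$ for $0\le j\le\frac\kappa4\log_2T$. The windows $B(\Omega_j)$ decrease, and by Lemma~\ref{lem:exact} each contains the ball of radius $cP^{-A}$ in its span. As $\log T\gg\log P$, the span is constant on a run of $\gg\log P$ consecutive indices. Along this run the volume drops by a factor $\ll P^{An}$ in total. So at some index $j$ it drops by a bounded factor. For symmetric convex bodies this implies $B(\Omega_{j+1})\supset\tau B(\Omega_j)$ with $\tau\gg1$.

Put $B'=B(\Omega_j)$ and $Z'=Z(\Omega_j)$. Then $Z'\ne Z$, because $\Omega_j\not\subset\Fl$. The claim, Lemma~\ref{lem:depth} and \eqref{eq:bracket} give $N_k\ll1/S$ on all of $B'$, for some $k\ll1$.

Let $\|F\|_{B'}\le1$ and $w\in B'$. Smoothing $F$ by the measure $\varphi_s$ attached to $B'$, and integrating along $\exp(tw)$, gives
\[
|\mu(F(\cdot\exp w))-\mu(F)|\ll s+s^{-k}/S.
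\]
With $\sigma=S^{-1/(k+1)}$ we obtain
\begin{equation}\label{eq:alminv}
\dd_{B'}(\mu b,\mu)\ll\sigma\qquad(b\in\exp B').
\end{equation}

\emph{Step 4: Conclusion.}
Let $m=\mu*\varphi_c=\rho\,\mu_{Z'}$. For $b\in\exp(cB')$, convolution with $\varphi_s$ changes $m$ and $mb$ by $O(s)$ in total variation. By (W2) and \eqref{eq:alminv}, $\|(mb-m)*\varphi_s\|\ll\sigma/s$. Hence $\|mb-m\|\ll\sigma^{1/2}$, and $b$ moves $\sqrt\rho$ by $O(\sigma^{1/4})$ in $L^2(Z')$.

The set $\exp(cB')$ contains a fixed identity neighborhood of $H$. By \eqref{eq:gap}, $\sqrt\rho$ is within $O(\sigma^{1/4})$ of an $H$-invariant function. So $m$ is within $O(\sigma^{1/4})$, in total variation, of an average of components of $Z'$. Lemma~\ref{lem:width} gives $\theta_{B'}(Z')\ll\sigma$. With \eqref{eq:width} and \eqref{eq:alminv} we conclude that $\dd_{B'}(\mu,\mu_{Z'})\ll\sigma^{1/4}$. This suffices, since $B'\subset B\cap\Fl'$.
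\end{proof}

\section{Rounding a window}\label{sec:round}

In this section $Z_1=xL\subset Z_2$ are intermediate orbits with Lie algebras $\Fl\subset\Fe$, and $B\supset\Fe[1/Q]$ is a window in $\Fe$. We put $\Lambda=\log Q$ and fix a small $\eta>0$ with $1/\eta\in\Z$.

\subsection{The space of ellipsoids}
A positive semidefinite operator $\Sigma$ on $\Fe$ defines an ellipsoid $B_\Sigma=\Sigma^{1/2}\Fe[1]$, with norm $|\cdot|_\Sigma$ on its span. The definite operators form a Hadamard manifold $\mathcal P$. Its metric is given by $d(\Sigma,\Sigma')^2=\sum\log^2\lambda_i$, where the $\lambda_i$ are the eigenvalues of $\Sigma^{-1}\Sigma'$. An element $h\in L$ acts isometrically by $h\Sigma=\Ad(h)\Sigma\Ad(h)^{t}$, and this action preserves determinants.

Diagonalize two forms $\Sigma,\Sigma'\in\mathcal P$ simultaneously, and let $\Sigma\vee\Sigma'$ and $\Sigma\wedge\Sigma'$ be the entrywise maximum and minimum. We abbreviate them by $\Sigma_\vee$ and $\Sigma_\wedge$. Both are within $d(\Sigma,\Sigma')$ of $\Sigma$. There are $\Psi,\Psi'\ge0$ with
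\begin{equation}\label{eq:lattice}
\Sigma=\Sigma_\wedge+\Psi,\qquad\Sigma'=\Sigma_\wedge+\Psi',\qquad\Sigma_\vee=\Sigma_\wedge+\Psi+\Psi',
\end{equation}
and $\det\Sigma_\vee\det\Sigma_\wedge=\det\Sigma\det\Sigma'$.

For $\Xi\in\mathcal P$ and $s>0$ put
\[
\mathcal G(s)=\log\frac{\det(\Sigma+s\Xi)\det(\Sigma'+s\Xi)}{\det(\Sigma_\vee+s\Xi)\det(\Sigma_\wedge+s\Xi)}.
\]
The mixed second derivative of $\log\det$ at a definite $\Theta$, in the directions $\Psi,\Psi'$, is $-\tr(\Theta^{-1}\Psi\Theta^{-1}\Psi')\le0$. So $\mathcal G\ge0$. Differentiating twice in $\log\lambda$ verifies the identity
\[
\log^2\lambda=2\int_0^\infty\Big(\log\frac{\lambda+s}{1+s}-\frac{\log\lambda}{1+s}\Big)\frac{ds}s.
\]
Summing it over eigenvalues gives
\begin{equation}\label{eq:submod}
d(\Sigma_\vee,\Xi)^2+d(\Sigma_\wedge,\Xi)^2=d(\Sigma,\Xi)^2+d(\Sigma',\Xi)^2-2\int_0^\infty\mathcal G(s)\frac{ds}s.
\end{equation}

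Let $\beta(\Sigma)$ be the Hilbert--Schmidt norm of the bracket of $\Fe$ with respect to $|\cdot|_\Sigma$. Fix for now $\Xi\le\mathrm{Id}$ with $\beta(\Xi)\ll1$. Call $\Sigma$ \emph{$\Xi$-round} if, for all $a\in\Fl$, the $\Sigma$-operator norm of $\ad a$ is at most $Q^\eta|a|_\Xi$.

\begin{lemma}\label{lem:gain}
If $\Sigma$ is not $\Xi$-round, there is $h=\exp a$, with $a\in\Fl$ and $|a|_\Xi\le Q^{-\eta}$, such that $\Sigma'=h\Sigma$ satisfies $d(\Sigma,\Sigma')\le1$ and $\int\mathcal G(s)\,ds/s\gg\Lambda$.
\end{lemma}

\begin{proof}
Choose $a_0\in\Fl$ with $|a_0|_\Xi\le Q^{-\eta}$ such that $\mathsf A=\ad a_0$ has $\Sigma$-norm $1$. Use coordinates in which $\Sigma=\mathrm{Id}$ and $\Xi=\mathrm{diag}(p_i)$ with $p_i$ increasing. Since $\beta(\Xi)\ll1$, we have $|\mathsf A_{ij}|\ll Q^{-\eta}(p_i/p_j)^{1/2}$. Cut the indices into blocks wherever $p_{i+1}/p_i>Q^{\eta/n}$. Then $\mathsf A$ is strictly block triangular, up to $o(1)$ as $Q\to\infty$.

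Take $a=\lambda a_0$, where $\lambda$ is a small constant depending on $n$. Then $\Sigma'=\mathrm{Id}+W$ with $W=\lambda(\mathsf A+\mathsf A^t)+O(\lambda^2)$. So $\|W\|\asymp\lambda$, while the diagonal blocks of $W$ are $O(\lambda^2)$. Let $W=W_+-W_-$ be the decomposition into positive and negative parts. Then $\Sigma_\vee=\mathrm{Id}+W_+$ and $\Sigma_\wedge=\mathrm{Id}-W_-$. With $\Pi_s=(\mathrm{Id}+s\Xi)^{-1}$, Taylor expansion of $\log\det$ gives, uniformly in $s$,
\[
\mathcal G(s)=\tr(\Pi_sW_+\Pi_sW_-)+O(\lambda^3)=\|W_+^{1/2}\Pi_sW_-^{1/2}\|_{\mathrm{HS}}^2+O(\lambda^3).
\]

Let $\pi_k$ be the projections onto the blocks. We have $\pi_kW_+\pi_k=\pi_kW_-\pi_k+O(\lambda^2)$ and $\tr(W_++W_-)\gg\lambda$. So for some $k$,
\[
\|W_+^{1/2}\pi_kW_-^{1/2}\|_{\mathrm{HS}}^2=\tr(\pi_kW_+\pi_kW_-)\gg\lambda^2.
\]
By the triangle inequality the same bound holds for some partial sum $\Pi=\pi_1+\dots+\pi_j$. Since $W_+W_-=0$, this $\Pi$ is neither $0$ nor $\mathrm{Id}$, so it corresponds to one of the cuts. Let $\log(1/s)$ range over the middle third of the gap in the $\log p_i$ at that cut. There $\Pi_s=\Pi+o(1)$, and so $\mathcal G(s)\gg\lambda^2$. This range has length at least $\eta\Lambda/(3n)$.
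\end{proof}

\subsection{A random walk}
The \emph{$\Xi$-walk} is defined as follows. If $\Sigma$ is $\Xi$-round, stay at $\Sigma$. Otherwise take $h$ from Lemma~\ref{lem:gain}, and move to $\Sigma\vee h\Sigma$ or $\Sigma\wedge h\Sigma$ with probability $1/2$ each.

We follow three functions along the walk. Let $F_1=\log\beta$. Let $F_2(\Sigma)$ and $F_3(\Sigma)$ be the logarithms of the Hilbert--Schmidt norms of the natural maps
\[
(\Fe,|\cdot|_\Sigma)\to(\Fe,|\cdot|_\Xi)\qquad\text{and}\qquad(\Fl,|\cdot|_\Xi)\to(\Fe,|\cdot|_\Sigma).
\]
Along a geodesic of $\mathcal P$, each $e^{2F_i}$ is a positive combination of exponentials. So $F_i$ is convex and $O(1)$-Lipschitz. Also $F_i(t^2\Sigma)=F_i(\Sigma)\pm\log t$.

\begin{lemma}\label{lem:walk}
Start the $\Xi$-walk at $\Sigma_0$ with $d(\Sigma_0,\Xi)\le A\Lambda$. There is $m\ll\Lambda$ such that, with probability $1-O(Q^{-\delta})$, the ellipsoid $\Sigma_m$ is $\Xi$-round and
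\[
F_i(\Sigma_k)\le F_i(\Sigma_0)+\eta^3\Lambda,\qquad|\log\det\Sigma_k-\log\det\Sigma_0|\le\eta^3\Lambda
\]
for $i=1,2,3$ and all $k\le m$.
\end{lemma}

\begin{proof}
Each $h$ used has $\Ad h=\mathrm{Id}+O(Q^{-\eta})$ in the $\Xi$-operator norm. So it changes $d(\cdot,\Xi)$ and each $F_i$ by $O(Q^{-\eta})$. Let $m=\lceil M\Lambda\rceil$ with $M$ a constant.

By \eqref{eq:submod} and Lemma~\ref{lem:gain}, $d(\Sigma_k,\Xi)^2$ has conditional drift at most $-c\Lambda$ until the walk is round, with $c$ independent of $M$. It starts below $A^2\Lambda^2$ and has increments $O_M(\Lambda)$. Take $M=2A^2/c$. By Azuma's inequality, $\Sigma_m$ is round with probability $1-O(e^{-\delta\Lambda})$. The sequence $\log\det\Sigma_k$ is a martingale with bounded increments, so Azuma's inequality controls it as well.

Fix $i$, and let $D(\Sigma)$ be the distance from $\Sigma$ to the closed convex set $\{F_i\le F_i(\Sigma_0)\}$. For $\Sigma'=h\Sigma$, the scaling property of $F_i$ gives $D(\Sigma')\le D(\Sigma)+O(Q^{-\eta})$. Let $p,p'$ be the points of the convex set nearest to $\Sigma,\Sigma'$. Then $d(p,p')\le1$.

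In a Hadamard manifold, the sum of the squared diagonals of a quadrilateral is at most the sum of the squared sides. Hence
\[
d(\Sigma,p')^2+d(\Sigma',p)^2\le D(\Sigma)^2+D(\Sigma')^2+2.
\]
Apply \eqref{eq:submod} with $p$ and with $p'$ in place of $\Xi$, and average. This gives
\[
D(\Sigma_\vee)^2+D(\Sigma_\wedge)^2\le D(\Sigma)^2+D(\Sigma')^2+1.
\]
As $D\ll\Lambda$ along the walk, $D(\Sigma_k)^2$ has conditional drift at most $O(1)$. By concavity, $(D(\Sigma_k)^2+\Lambda)^{1/2}$ has drift at most $O(\Lambda^{-1/2})$, and its increments are bounded. Azuma's inequality shows that for any fixed $c'>0$ it stays below $c'\Lambda$, with probability $1-O(Q^{-\delta})$. Since $F_i$ is Lipschitz, this proves the lemma.
\end{proof}

A single walk with $\Xi=\mathrm{Id}$ would nearly preserve the volume of the ellipsoid. However, it could move volume from $\Fe/\Fl$ into $\Fl$, where it does not count in \eqref{eq:proj}. We prevent this by changing $\Xi$ slowly.

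\begin{proposition}\label{prop:round}
There is a random sequence in $\mathcal P$ of length $O(\Lambda)$, starting at the inscribed John ellipsoid of $B$, in which every move is of one of two kinds:
\begin{enumerate}
\item[(M1)] $\Sigma\mapsto\Sigma+\Upsilon$, where $0\le\Upsilon\le Q^{4\eta}\Sigma$ and $\Upsilon$ has image in $\Fl$;
\item[(M2)] $\Sigma\mapsto\Sigma\vee h\Sigma$ or $\Sigma\wedge h\Sigma$ with equal probability, where $h\in\exp\Fl[1]$ and $d(\Sigma,h\Sigma)\le1$.
\end{enumerate}
Every term satisfies
\begin{gather}
\beta(\Sigma)\le Q^{3\eta},\qquad\Fe[Q^{-A}]\subset B_\Sigma\subset\Fe[Q^\eta],\label{eq:control}\\
E_{B_\Sigma}(Z_1,Z_2)\ge Q^{-O(\eta)}E_B(Z_1,Z_2).\label{eq:source}
\end{gather}
With probability $1-O(Q^{-\delta})$ the last term is $\mathrm{Id}$-round.
\end{proposition}

Here $\vol_{B_\Sigma}$ and $E_{B_\Sigma}$ are defined by the same formulas as for windows.

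\begin{proof}
Let $\Xi_0$ define the John ellipsoid of $B$, and put $\Xi_j=\Xi_0^{1-j\eta}$ for $j\le1/\eta$. These points lie on the geodesic from $\Xi_0$ to $\mathrm{Id}$, so $\beta(\Xi_j)\ll1$ by convexity. Also
\[
B_{\Xi_{j-1}}\subset B_{\Xi_j}\subset O(Q^\eta)B_{\Xi_{j-1}}.
\]
Let $\Upsilon_j$ define the ellipsoid $\Fl\cap B_{\Xi_j}$.

Start at $\Xi_0$, which is $\Xi_0$-round. In phase $j=1,\dots,1/\eta$, add $\Upsilon_j$ and then run the $\Xi_j$-walk as in Lemma~\ref{lem:walk}. Abort the whole sequence as soon as a conclusion of that lemma fails. Each phase moves a distance $O(\Lambda)$ in $\mathcal P$. So the lemma applies in each phase, $B_\Sigma\supset\Fe[Q^{-A}]$ throughout, and we abort with probability $O(Q^{-\delta})$. At the moment of abortion, the inequalities of the lemma still hold up to $O(1)$.

At the start of a phase, $F_2$ increases by at most $O(1)$ and $F_3$ becomes at most $O(1)$. Hence during the walk of phase $j$,
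\begin{equation}\label{eq:sandwich}
B_\Sigma\subset O(Q^{\eta^2})B_{\Xi_j},\qquad\Fl\cap B_{\Xi_j}\subset O(Q^{\eta^2})B_\Sigma.
\end{equation}
This gives $B_\Sigma\subset\Fe[Q^\eta]$ and the bound on $\Upsilon_{j+1}$ required in (M1).

If $\Sigma$ is $\Xi_{j-1}$-round, then $[B_{\Upsilon_j},B_\Sigma]\subset O(Q^{2\eta})B_\Sigma$. Also $[B_{\Upsilon_j},B_{\Upsilon_j}]\subset O(1)B_{\Upsilon_j}$. So $\beta(\Sigma+\Upsilon_j)\ll\beta(\Sigma)+Q^{2\eta}$. Each walk multiplies $\beta$ by at most $O(Q^{\eta^3})$. This proves \eqref{eq:control}.

Adding $\Upsilon_j$ does not change the image of $B_\Sigma$ in $\Fe/\Fl$. During one walk, $\Leb(B_\Sigma)$ changes by a factor $Q^{O(\eta^2)}$ at most. By \eqref{eq:sandwich} the same is true of $\Leb(B_\Sigma\cap\Fl)$. There are $1/\eta$ phases, so \eqref{eq:source} follows from \eqref{eq:proj}.
\end{proof}

\subsection{Entropy along the walk}
Assume now that $|g|\le Q$, $\vol(Z_2)\le Q$ and $\theta(Z_1)\le1$. Put $R=Q^{\varepsilon/(4n)}$, and let $\eta$ be small in terms of $\varepsilon$ and $n$.

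For $\Sigma\ge0$, let $\xi$ be a centered Gaussian vector with covariance $\Sigma$, conditioned on $|\xi|_\Sigma\le\Lambda$. Let $\chi_\Sigma$ be the law of $\exp(\xi/R)$. Let $\mu'$ be $\mu_{Z_1}$ conditioned on the good set of Lemma~\ref{lem:mass}(ii). For a probability measure $m=\rho\,\mu_{Z_2}$ put $\mathrm{Ent}(m)=\int\rho\log\rho\,d\mu_{Z_2}$, and define
\[
\Delta(\Sigma)=\mathrm{Ent}(\mu'*\chi_\Sigma).
\]

\begin{lemma}\label{lem:entropy}
Along the sequence $(\Sigma_k)$ of Proposition~\ref{prop:round} we have $0\le\Delta\ll\Lambda$ and
\begin{gather}
\Delta(\Sigma_k)\le\mathbb E[\Delta(\Sigma_{k+1})\mid\Sigma_0,\dots,\Sigma_k]+O(R^{-1/5}),\label{eq:submart}\\
\Delta(\Sigma_k)\ll\Lambda\big(Q^{-1}+\dd_{R^{-2}B_{\Sigma_k}}(\mu_{Z_1},\mu_{Z_2})\big)^{1/2}.\label{eq:entsmall}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:control}, $\chi_\Sigma$ is supported near the identity and has Haar density at most $Q^A$. By the choice of $\mu'$, every measure whose entropy is taken below therefore has density at most $Q^A$. This gives $\Delta\ll\Lambda$. For two such measures, the modulus of continuity of $t\log t$ on $[0,Q^A]$ and Jensen's inequality give
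\begin{equation}\label{eq:cont}
|\mathrm{Ent}(m)-\mathrm{Ent}(m')|\ll\Lambda\|m-m'\|^{1/2}.
\end{equation}

For $|F|\le1$, the function $z\mapsto\int F(zb)\,d\chi_\Sigma(b)$ has norm $O(1)$ with respect to the window $R^{-2}B_\Sigma$. Thus $\|\mu_{Z_1}*\chi_\Sigma-\mu_{Z_2}\|\ll\dd_{R^{-2}B_\Sigma}(\mu_{Z_1},\mu_{Z_2})$, and \eqref{eq:entsmall} follows from \eqref{eq:cont}.

Next, the smoothing kernels almost commute. Let $|w|_\Sigma,|w'|_\Sigma\ll\Lambda Q^{2\eta}$. Multiply $\exp(\xi/R)$, $\exp(w/R)$ and $\exp(w'/R)$ in any order. By the Baker--Campbell--Hausdorff formula and \eqref{eq:control}, the result is $\exp((\xi+w+w'+\zeta(\xi))/R)$. Here $\zeta$ has $C^1$-norm at most $Q^{O(\eta)}/R$ in $\Sigma$-orthonormal coordinates. By a change of variables, the law of the product is within $O(R^{-1/2})$ of that of $\exp((\xi+w+w')/R)$. The Gaussian tails cost only $O(e^{-c\Lambda^2})$. In particular,
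\begin{equation}\label{eq:comm}
\|\chi_\Sigma*\chi_\Psi-\chi_{\Sigma+\Psi}\|+\|\chi_\Psi*\chi_\Sigma-\chi_{\Sigma+\Psi}\|\ll R^{-1/2}\qquad(0\le\Psi\le Q^{4\eta}\Sigma).
\end{equation}

Write $\approx$ for equality up to $O(R^{-1/5})$. We have $\|\mu'h-\mu'\|\ll1/Q$ for $h\in L$. For a move (M1), \eqref{eq:comm} and \eqref{eq:cont} therefore give
\[
\Delta(\Sigma+\Upsilon)\approx\mathrm{Ent}(\mu'*\chi_\Upsilon*\chi_\Sigma)\approx\Delta(\Sigma).
\]

For a move (M2), $\chi_{h\Sigma}$ is the conjugate of $\chi_\Sigma$ by $h$. As $\mathrm{Ent}$ is translation invariant, $\Delta(h\Sigma)\approx\Delta(\Sigma)$. Use \eqref{eq:lattice} with $\Sigma'=h\Sigma$. Let $y,b,b'$ be independent, with laws $m=\mu'*\chi_{\Sigma_\wedge}$, $\chi_\Psi$ and $\chi_{\Psi'}$. The mutual information of $b$ and $yb$ is
\[
I(b;yb)=\mathbb E_b\,\mathrm{Ent}(mb)-\mathrm{Ent}(m*\chi_\Psi)\approx\Delta(\Sigma_\wedge)-\Delta(\Sigma).
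\]
By almost commutativity, $(mb)*\chi_{\Psi'}$ is within $O(R^{-1/2})$ of $(m*\chi_{\Psi'})b$. Hence
\[
I(b;ybb')=\mathbb E_b\,\mathrm{Ent}((mb)*\chi_{\Psi'})-\mathrm{Ent}(m*\chi_\Psi*\chi_{\Psi'})\approx\Delta(h\Sigma)-\Delta(\Sigma_\vee).
\]
The data processing inequality $I(b;ybb')\le I(b;yb)$ now gives \eqref{eq:submart}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

For (b), take $f=\max(0,1-d_B(\cdot,Z')/c)$ with $c$ small. By (W3) its support has $\mu_Z$-measure $\ll E_B(Z',Z)$. Part (a) is the case $Z_1=Y$ of the following statement.

\begin{proposition}\label{prop:main}
Let $Z_1\subset Z_2$ be intermediate orbits with Lie algebras $\Fl\subset\Fe$. Assume that $|g|\le Q$, $\vol(Z_2)\le Q$ and $\theta(Z_1)\le Q^{-\varepsilon}$. Let $B\supset\Fe[1/Q]$ be a window in $\Fe$ with $E_B(Z,Z_2)\ge Q^\varepsilon$ for all intermediate orbits $Z_1\subset Z\subsetneq Z_2$. Then $\dd_B(\mu_{Z_1},\mu_{Z_2})\ll Q^{-\delta}$.
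\end{proposition}

\begin{proof}
We use induction on $\dim Z_2-\dim Z_1$, for all $\varepsilon$ at once. The case $Z_1=Z_2$ is trivial. The induction hypothesis and Proposition~\ref{prop:step} will be applied with $Q^A$ in place of $Q$, and with a smaller $\varepsilon$ that depends only on the present one. All orbits below lie between $Z_1$ and $Z_2$.

Take $R=Q^{\varepsilon/(4n)}$ and $\eta$ small, and run the sequence of Proposition~\ref{prop:round}. To a term $\Sigma$ attach
\[
B'=R^{-2}B_\Sigma,\qquad B''=R^{-3}B_\Sigma.
\]
These are windows by \eqref{eq:control}. Call $\Sigma$ \emph{critical} if $E_{B''}(Z,Z_2)<1$ for some $Z$. The first term is not critical. Stop at the first critical term, or at the end of the sequence if there is none. Let $\Sigma$ be the term at which we stop.

By \eqref{eq:proj}, one move changes each $E_{B''}(Z,Z_2)$ by a bounded factor. So $E_{B''}(Z,Z_2)\gg1$ for all $Z$, and
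\begin{equation}\label{eq:room}
E_{B'}(Z,Z_2)\gg R\qquad(Z\ne Z_2).
\end{equation}

\begin{claim}
If $\Sigma$ is critical or $\mathrm{Id}$-round, then $\dd_{B'}(\mu_{Z_1},\mu_{Z_2})\ll Q^{-\delta}$.
\end{claim}

Suppose first that $\Sigma$ is critical. Choose $Z$ such that $\vol_{B''}(Z)$ is smaller than $\vol_{B''}(Z_2)$ and at most twice its infimum over all orbits. Then $Z\ne Z_2$. Also $Z\ne Z_1$, because \eqref{eq:source} gives $E_{B''}(Z_1,Z_2)\ge Q^{\varepsilon/4-O(\eta)}>1$.

By \eqref{eq:control} we have $\vol(Z)\le Q^A$. By the choice of $Z$ we have $E_{B'}(Z',Z)\ge R/2$ for all $Z'\subsetneq Z$. So the induction hypothesis applies to $Z_1\subset Z$, with the intersection of $B'$ and the Lie algebra of $Z$ as the window. It shows that $\mu_{Z_1}$ and $\mu_Z$ are $O(Q^{-\delta})$-close for that window, and hence also for $B'$ and for the unit ball. Lemma~\ref{lem:width} gives $\theta(Z)\ll Q^{-\delta}$. By \eqref{eq:room}, the induction hypothesis now applies to $Z\subset Z_2$ and $B'$. The triangle inequality proves the claim in this case.

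Suppose next that $\Sigma$ is $\mathrm{Id}$-round. Lemma~\ref{lem:norm} gives an ellipsoid $B^\flat$ with
\[
Q^{-n\eta}B'\subset B^\flat\subset B',\qquad[\Fl[1],B^\flat]\subset nB^\flat.
\]
For small $\eta$, \eqref{eq:control} shows that $B^\flat$ is a window inside $\Fe[c_0]$. Hence so is the convex hull $\widetilde B$ of $B^\flat\cup\Fl[c_0]$. By \eqref{eq:proj} and \eqref{eq:room}, $E_{\widetilde B}(Z,Z_2)\ge R^{1/2}$ for all $Z\ne Z_2$.

Proposition~\ref{prop:step} provides $Z'\supsetneq Z_1$ with $\dd_{\widetilde B\cap\Fl'}(\mu_{Z_1},\mu_{Z'})\ll Q^{-\delta}$. Then $\theta(Z')\ll Q^{-\delta}$ by Lemma~\ref{lem:width}. The induction hypothesis for $Z'\subset Z_2$ yields $\dd_{\widetilde B}(\mu_{Z_1},\mu_{Z_2})\ll Q^{-\delta}$.

Given $f$ with $\|f\|_{B^\flat}\le1$, average it against a fixed smooth probability density supported near the identity in $L$. This changes neither of the two integrals. The result is $O(1)$-Lipschitz along $B^\flat$ and along $\Fl[1]$, so it has $\widetilde B$-norm $O(1)$. For our two measures we thus have $\dd_{B'}\le\dd_{B^\flat}\ll\dd_{\widetilde B}$. The claim follows.

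By Proposition~\ref{prop:round}, the claim applies with probability $1-O(Q^{-\delta})$. In that event $\Delta(\Sigma)\ll Q^{-\delta}$ by \eqref{eq:entsmall}, and in any event $\Delta(\Sigma)\ll\Lambda$. Summing \eqref{eq:submart} over the $O(\Lambda)$ moves before the stopping time gives
\[
\Delta(\Sigma_0)\le\mathbb E\,\Delta(\Sigma)+O(\Lambda R^{-1/5})\ll Q^{-\delta}.
\]
By Pinsker's inequality, $\|\mu_{Z_1}*\chi_{\Sigma_0}-\mu_{Z_2}\|\ll Q^{-\delta}$. Finally, $\chi_{\Sigma_0}$ is supported in $\exp(\Lambda R^{-1}B)$, so $\dd_B(\mu_{Z_1},\mu_{Z_1}*\chi_{\Sigma_0})\le\Lambda/R$.
\end{proof}

\section{Consequences}\label{sec:cor}

In this section implicit constants may depend on $\Gamma$.

\begin{proof}[Derivation of Theorem~\ref{thm:W}]
We may assume that $D$ is large. Let $Q=D^a$ with $a>0$ small. By reduction theory (see \cite[\S2.2]{Wieser}) we can choose $x=\Gamma g\in Y$ with $|g|\ll\minht(Y)^A$. If $|g|>Q$, the assertion is trivial for small $\delta$.

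Otherwise choose an intermediate orbit $Z$ for which $Q^{\dim Z}\vol(Z)$ is at most twice its infimum. Then $\vol(Z)\le Q^{n+1}$, and $\vol(Z')\ge Q\vol(Z)/2$ for all $Z'\subsetneq Z$. Apply Theorem~\ref{thm:main} with $Q^{n+1}$, with $\varepsilon=1/(2n+2)$, and with the unit ball. It shows that $\mu_Y$ and $\mu_Z$ agree up to $O(Q^{-\delta})$ on functions of Lipschitz norm $1$.

By Lemma~\ref{lem:width} the width of $Z$ is small. So by Lemma~\ref{lem:height} its discriminant is $\ll Q^A$, with $A$ independent of $a$. For small $a$ this is less than $D$, which forces $Z=xG^+$. For large $d$ the Lipschitz norm is $O(\mathcal S_d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
Let $B=B_{\mathfrak k,r}$ be as in \eqref{eq:tube}. By \eqref{eq:proj}, $E_B(Z,xG^+)\asymp t_r(Z)$. For a function $F$ on $xG^+/K$ with $|F|\le1$, let $f$ be its average over balls of radius $r$. Then $f$ is $O(1/r)$-Lipschitz, and its lift to $xG^+$ is $K$-invariant. So $\|f\|_B\ll1$.

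Apply Theorem~\ref{thm:main}(a) with $Q\asymp1/r$ and $\varepsilon/2$, and take the supremum over $F$. The ratio of the mass of a ball to its expected mass, as a function of the center, is then within $O(r^\delta)$ of $1$ in $L^1$. Markov's inequality gives the first assertion, with $\delta/2$.

The preimage in $xG^+$ of the $r$-neighborhood of the image of $Z$ is covered by $O(1)$ right $K$-translates of $Z\exp(cB_{\mathfrak k,r'})$, for some $r'\asymp r$. By (W3), each translate has measure $\ll t_r(Z)$. This gives the second assertion.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AELM} M.~Aka, M.~Einsiedler, H.~Li and A.~Mohammadi, \emph{On effective equidistribution for quotients of $\SL(d,\R)$}, arXiv:1607.08464.
\bibitem{BH} T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint (2024).
\bibitem{BCCT} J.~Bennett, A.~Carbery, M.~Christ and T.~Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008).
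\bibitem{Bochi} J.~Bochi, \emph{Inequalities for numerical invariants of sets of matrices}, Linear Algebra Appl. \textbf{368} (2003).
\bibitem{Borel} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.
\bibitem{BS} M.~Burger and P.~Sarnak, \emph{Ramanujan duals II}, Invent. Math. \textbf{106} (1991).
\bibitem{Clozel} L.~Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. \textbf{151} (2003).
\bibitem{ELMW} M.~Einsiedler, E.~Lindenstrauss, A.~Mohammadi and A.~Wieser, \emph{Effective equidistribution of semisimple adelic periods and representations of quadratic forms}, arXiv:2503.21068.
\bibitem{EMMV} M.~Einsiedler, G.~Margulis, A.~Mohammadi and A.~Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. \textbf{33} (2020).
\bibitem{EMV} M.~Einsiedler, G.~Margulis and A.~Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. \textbf{177} (2009).
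\bibitem{HR} P.~Humphries and M.~Radziwi\l\l, \emph{Optimal small scale equidistribution of lattice points on the sphere, Heegner points, and closed geodesics}, Comm. Pure Appl. Math. \textbf{75} (2022).
\bibitem{JK} S.~Jana and A.~Kamber, \emph{Optimal Diophantine exponents for $\SL(n)$}, arXiv:2211.05106.
\bibitem{KV} V.~Kaimanovich and A.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983).
\bibitem{KM} D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).
\bibitem{Lin} Z.~Lin, \emph{Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups}, arXiv:2511.15696.
\bibitem{LM} E.~Lindenstrauss and A.~Mohammadi, \emph{Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, arXiv:2112.14562.
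\bibitem{LMY} E.~Lindenstrauss, A.~Mohammadi and L.~Yang, \emph{Polynomially effective equidistribution for unipotent orbits in products of $\SL_2$ factors}, arXiv:2601.09983.
\bibitem{Madiman} M.~Madiman, \emph{On the entropy of sums}, Proc. IEEE Information Theory Workshop (2008).
\bibitem{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems \textbf{15} (1995).
\bibitem{Ratner} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. \textbf{134} (1991).
\bibitem{Wieser} A.~Wieser, \emph{Effective equidistribution of orbits under semisimple groups on congruence quotients}, arXiv:2407.12760.
\end{thebibliography}

\end{document}
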